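\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\rg}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

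\title{The endpoint anisotropic Michael-Simon inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the $L^{m/(m-1)}$ norm of the multiplicity of a rectifiable $m$-varifold by its anisotropic first variation. This endpoint form of the Michael-Simon inequality holds in every dimension and codimension for anisotropies $C^1$-close to the area, and for convex even hypersurface anisotropies of bounded eccentricity in high dimensions. The rank condition (AC1) alone yields no fixed exponent above $1$, which answers a question of De Philippis, Gennaioli, Pigati, and Rindler. We also show that (AC1) defines the largest $C^1$-open class on which the usual inequality holds, and that this inequality fails for some uniformly polyconvex integrands in every codimension at least two.
\end{abstract}

\maketitle

\section{Introduction}

We prove an anisotropic Michael-Simon inequality with the optimal dependence on the multiplicity. Throughout, $2\le m<N$, and an anisotropy is a function $\Psi\in C^1(\bG(N,m),(0,\infty))$. For a rectifiable $m$-varifold $V=v(M,\theta)$ in $\bR^N$, the anisotropic version of the inequality of Allard~\cite{All72} and Michael-Simon~\cite{MS} reads
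\begin{equation}\label{MS}
\|V\|(\bR^N)\le C\,\cH^m(M)^{\frac1m}\,|\delta_\Psi V|(\bR^N).
\end{equation}
The classical proofs use the monotonicity formula, which is special to the area~\cite{All74}. De Philippis and Pigati~\cite{DP} proved~\eqref{MS} for surfaces in $\bR^3$ and $\Psi$ close to the area. Firester and Tsiamis~\cite{FT}, using the work of Gennaioli and Rindler~\cite{GR}, proved it near the area in every dimension and codimension, and near every convex even hypersurface anisotropy.

De Philippis, Gennaioli, Pigati, and Rindler~\cite{DGPR} then obtained~\eqref{MS} under the rank condition (AC1), recalled in Section~\ref{sec:prelim}. They also bounded $\theta$ in $L^{p,\infty}$ for some $p=p(\Psi)>1$, and asked whether one can reach $p=\frac m{m-1}$~\cite[Theorem~1.4 and Remark~1.5]{DGPR}. Our main result reaches this exponent, in the strong norm, under the hypothesis of~\cite[Theorem~1.1]{FT} with a possibly smaller constant $\ve_{N,m}$.

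\begin{theorem}\label{thm:main}
For every $2\le m<N$ there are $\ve_{N,m}>0$ and $C_N<\infty$ such that, if $\sup_T\|B_\Psi(T)-T\|<\ve_{N,m}$, then every rectifiable $m$-varifold $V=v(M,\theta)$ in $\bR^N$ of finite mass satisfies
\begin{equation}\label{END}
\Bigl(\int_M\theta^{\frac m{m-1}}\,d\cH^m\Bigr)^{\frac{m-1}m}\le C\,|\delta_\Psi V|(\bR^N)
\end{equation}
with $C=C_N$.
\end{theorem}

No other exponent is compatible with scaling. By H\"older's inequality,~\eqref{END} gives $\|V\|(E)\le C\cH^m(E)^{1/m}|\delta_\Psi V|(\bR^N)$ for every Borel set $E$, and~\eqref{MS} is the case $E=M$. For the area itself,~\eqref{END} follows by applying Serre's determinant inequality~\cite{Serre} to the projected stresses of~\cite{FT}; see also~\cite{MeSch}. That argument needs positive semidefinite stresses, a property which is lost under perturbation.

In high dimensions we do not need $\Psi$ to be close to the area. The general statement is Theorem~\ref{thm:general}, and it contains the following.

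\begin{theorem}\label{thm:convex}
For every $\Lambda_0\ge1$ there is an $m_0$ with the following property. If $m\ge m_0$ and $\Psi_0$ is a convex even anisotropy on $\bG(m+1,m)$ with $\max\Psi_0\le\Lambda_0\min\Psi_0$, then~\eqref{END} holds with $C=C(m,\Psi_0)$ for every $\Psi$ in a $C^1$ neighborhood of $\Psi_0$.
\end{theorem}

Applying~\eqref{END} to $v(M,u\theta)$ gives a Sobolev inequality that requires no lower density bound; compare~\cite[Corollary~1.5]{FT}.

\begin{corollary}
In the setting of either theorem, if $\delta_\Psi V$ is a finite measure and $0\le u\in C^1_c(\bR^N)$, then
\[
\Bigl(\int u^{\frac m{m-1}}\,\theta^{\frac1{m-1}}\,d\|V\|\Bigr)^{\frac{m-1}m}\le C\Bigl[\int|\nabla^Vu|\,d\|V\|+\int u\,d|\delta_\Psi V|\Bigr].
\]
\end{corollary}

Some hypothesis beyond (AC1) is needed in these results. In full generality, the question of~\cite{DGPR} has a negative answer for every exponent.

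\begin{theorem}\label{thm:spiral}
For every $2\le m<N$ and $p>1$, there are a smooth anisotropy satisfying \textup{(AC1)} and a compactly supported integral $m$-varifold with finite anisotropic first variation whose multiplicity does not belong to $L^{p,\infty}(\cH^m)$.
\end{theorem}

For the weaker inequality~\eqref{MS}, we prove that (AC1) is the correct hypothesis.

\begin{theorem}\label{thm:necessary}
An anisotropy $\Psi_0$ satisfies \textup{(AC1)} if and only if every $\Psi$ in some $C^1$ neighborhood of $\Psi_0$ satisfies~\eqref{MS}, with a constant depending on $\Psi$, for all compactly supported integral varifolds. Moreover, the anisotropies that satisfy~\eqref{MS} but not \textup{(AC1)} form a meagre subset of $C^1$.
\end{theorem}

The ``only if'' direction is~\cite[Theorem~1.6]{DGPR}, since (AC1) is open; the converse is new. One may still hope that~\eqref{MS} holds for the classical elliptic integrands. We call $\Psi$ \textbf{uniformly polyconvex} if it is induced by a norm on $\bigwedge_m\bR^N$ whose square is smooth with positive definite Hessian away from the origin. In codimension one these satisfy~\eqref{MS} by~\cite[Theorem~1.2]{FT}. This is the only such codimension.

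\begin{theorem}\label{thm:polyconvex}
\begin{enumerate}[(i)]
\item If $N\ge m+2$, there is a uniformly polyconvex anisotropy for which~\eqref{MS} fails on integral varifolds.
\item If $N\ge m+5$, there is an inner product norm on $\bigwedge_m\bR^N$ with a smooth, properly embedded, stationary submanifold whose area in $B_R$ grows like $R^{m-1}$. For this anisotropy, even $\|V\|(\bR^N)^{\frac{m-1}m}\le C|\delta_\Psi V|(\bR^N)$ fails on smooth compact submanifolds with boundary.
\end{enumerate}
\end{theorem}

The closest earlier result is due to Jakimiuk, Kolasi\'nski, and Le\'sniak~\cite{JKL}. They found inner product norms violating (AC1) when $N\ge m+3$ and left $N=m+2$ open. Our proof also settles that case; see Remark~\ref{rmk:final}.

\subsection{Strategy of the proof}

We convolve the varifold with a Gaussian of width $r$ and prove an almost monotonicity formula for a weighted $L^{m/(m-1)}$ norm of the resulting density. The weight is a concave function of the local variance of the stress, and its concavity pays for the failure of the classical formula.

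Several ingredients come from earlier work. The dissipation of the averaged stress along the heat flow is due to~\cite{GR}. Its combination with a spectral cutoff, the log-semiconvexity of Gaussian averages, and the identity~\eqref{ibp} appears in~\cite[\S3]{DGPR} at the level of the entropy. Monotone $L^p$ quantities along the heat flow were used for the multilinear Kakeya problem in~\cite{BCT}. The new points are the variance weight, a combination of two weights that reaches the endpoint near the area, and the summation over all scales of the errors, which are scale invariant at this exponent.

Theorem~\ref{thm:spiral} comes from a self-similar spiral network. For Theorem~\ref{thm:necessary}, we show that for a generic anisotropy every balanced system of forces on lattice simplices is carried by a signed polyhedral chain. This turns an average stress of rank less than $m$ into long, almost stationary tubes.

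\section{Preliminaries}\label{sec:prelim}

We identify planes with orthogonal projections. For matrices, $\|\cdot\|$ is the operator norm, $|\cdot|$ is the Hilbert-Schmidt norm, and $\sigma_1\ge\sigma_2\ge\cdots$ are the singular values. The operator $\Div$ acts on rows.

Extend $\Psi$ to an even, one-homogeneous function on simple $m$-vectors. If $\xi$ is a unit $m$-vector spanning $T$, the \textbf{stress} and the \textbf{first variation} are given by
\begin{equation}\label{stress}
\la B_\Psi(T),L\rg=\frac d{dt}\Big|_{t=0}\Psi(e^{tL}\xi),\qquad [\delta_\Psi V](X)=\int\la B_\Psi(T),DX(x)\rg\,dV(x,T);
\end{equation}
see~\cite[Lemma~A.2]{DDG}. One has $B_\Psi(T)=\Psi(T)T+T^\perp d\Psi(T)T$. Thus $\Psi\mapsto B_\Psi(T)$ is linear and identifies the $1$-jets at $T$ with the space
\[
\mathcal S_T:=\{S:S=ST,\ TS\in\bR T\},\qquad\dim\mathcal S_T=1+m(N-m),
\]
and $\sup_T|B_\Psi(T)|$ is equivalent to the $C^1$ norm.

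The normalized stress $P(T):=B_\Psi(T)/\Psi(T)$ satisfies $P(T)=P(T)T$ and $\tr P(T)=m$. Let $\cK_\Psi$ be the convex hull of its image. The \textbf{rank condition (AC1)}, the first half of the atomic condition of~\cite{DDG}, asks that every element of $\cK_\Psi$ have rank at least $m$. It is open in $C^1$, and by compactness it is equivalent to the existence of $\Lambda\ge1$ with
\begin{equation}\label{Lambda}
\|P(T)\|\le\Lambda,\qquad|P(T)-P(T')|\le\Lambda,\qquad\sigma_m(a)\ge\Lambda^{-1}\qquad\text{for all }T,T'\text{ and }a\in\cK_\Psi.
\end{equation}

The next lemma prescribes the stress at finitely many planes.

\begin{lemma}\label{lem:bump}
Let $T_j$ be finitely many distinct planes, let $E_j=T_j^\perp E_jT_j$, and let $\delta>0$. There is a smooth $\psi$ on $\bG(N,m)$ with $|\psi|\le\delta$ and $B_\psi(T_j)=E_j$ such that, for each $T$, either $B_\psi(T)=0$, or $|T-T_j|\le\delta$ and $|B_\psi(T)-cE_j|\le\delta$ for some $j$ and $c\in[0,1]$.
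\end{lemma}
\begin{proof}
Take smooth $l_j$ with $B_{l_j}(T_j)=E_j$, so that $l_j(T_j)=0$. Take cutoffs $0\le\chi_j\le1$, equal to $1$ near $T_j$, with small disjoint supports. Let $\psi=\sum_j\chi_j\,s\arctan(l_j/s)$. On the support of $\chi_j$ we have $B_\psi(T)=c\,T^\perp B_{l_j}(T)+O(s)$ with $c=\chi_j/(1+l_j^2/s^2)$. It suffices to take $s$ small.
\end{proof}

\subsection{Gaussian averages}

From here until the end of the proof of Theorem~\ref{thm:main}, we fix $p:=\frac m{m-1}\in(1,2]$ and assume~\eqref{Lambda}. Let $V\ne0$ have compact support and finite first variation. Write $\mu$ for the weight of $\Psi(T)V$ and $\beta:=|\delta_\Psi V|$.

Let $\gamma_r(x)=(2\pi r^2)^{-N/2}e^{-|x|^2/2r^2}$, $\gamma=\gamma_1$, and $\rho=\gamma*\mu$. For a function $f(x,y,T)$, define
\[
\bE f(x):=\frac1{\rho(x)}\int f(x,y,T)\,\gamma(x-y)\,\Psi(T)\,dV(y,T).
\]
With $Z:=y-x$, we will use the quantities
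\begin{gather*}
v:=\bE Z=\nabla\log\rho,\qquad Y:=Z-v,\qquad q:=\bE|Y|^2,\qquad\omega:=1+\bE|Z|^2=1+q+|v|^2,\\
a:=\bE P\in\cK_\Psi,\qquad\tau:=\bE|P-a|^2\le\Lambda^2,\qquad\varphi:=\bE[PZ].
\end{gather*}
We call $\tau$ the \textbf{variance of the stress}. Differentiation gives $\partial_j\bE f=\bE[fY_j]+\bE[\partial_{x_j}f]$, and hence
\begin{equation}\label{derivs}
\partial_ja=\bE[PY_j],\qquad|\nabla a|^2+|\nabla\tau|^2\le Cq,\qquad\dv v=q-N,\qquad D\varphi=\bE[PZ\otimes Y]-a.
\end{equation}
By~\eqref{stress}, we also have
\begin{equation}\label{pde}
\rho\varphi=\Div(\rho a)=-\gamma*\delta_\Psi V.
\end{equation}
Since $V$ has compact support, these averages and their derivatives grow at most polynomially, while $\rho$ has Gaussian decay. This justifies every integration by parts below.

Let $\tilde\gamma(x)=e^{-|x|^2/4}$, $\tilde\rho=\tilde\gamma*\mu$, and $\tilde\beta=\tilde\gamma*\beta$. All terms involving $\varphi$ will be bounded by the \textbf{error}
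\[
\cE=\cE(V):=\int_{\bR^N}\tilde\rho^{\,p-1}\min\{\tilde\rho,\tilde\beta\}\,dx.
\]

\begin{lemma}\label{lem:error}
It holds that $\int\rho^p(|\varphi|+|D\varphi|)\,\omega\le C(N,\Lambda)\,\cE$.
\end{lemma}
\begin{proof}
By~\eqref{derivs}, $|\varphi|+|D\varphi|\le C\omega$. By~\eqref{pde}, $\rho(|\varphi|+|D\varphi|)\le C(1+|v|)\tilde\beta$. The integrand is therefore at most $C\rho^{p-1}\omega^2\min\{\rho,\tilde\beta\}$. For $k=\frac2{p-1}$, Jensen's inequality gives $\rho\,\omega^k\le\rho\,\bE(1+|Z|^2)^k\le C\tilde\rho$.
\end{proof}

\section{Almost monotonicity and the summation of errors}

A \textbf{variance weight} is a smooth, non-decreasing, concave function $w:[0,\infty)\to[1,\infty)$. We also write $w$ for $w\circ\tau$, and set
\[
h:=\rho w,\qquad\ell:=\log h,\qquad\cD_{ij}:=\frac{2w'\la\partial_ia,\partial_ja\rg-w''\partial_i\tau\,\partial_j\tau}w,\qquad d:=\tr\cD.
\]
The matrix $\cD$ is positive semidefinite. Let $h_r$ be defined like $h$, with $\gamma_r$ in place of $\gamma$, and let
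\[
Q_w(V,r):=r^{(N-m)(p-1)}\int_{\bR^N}h_r^p\,dx,\qquad Q_w':=\partial_rQ_w(V,r)\big|_{r=1}.
\]

\begin{lemma}\label{lem:derivative}
The matrix $\cC:=D^2\ell+I+\cD$ is positive semidefinite, and
\[
Q_w'=\int h^p\bigl[d+(p-1)(\tr\cC-m)\bigr].
\]
If $w\equiv1$, then $d=0$ and $\tr\cC=q$.
\end{lemma}
\begin{proof}
We have $h=H(U)$, where $U=\rho\,\bE(1,P,|P|^2)$ and $H(\rho,\rho a,\rho b):=\rho\,w(b-|a|^2)$ is one-homogeneous. Direct differentiation gives $D^2H(U)[\partial_iU,\partial_jU]=-h\cD_{ij}$ and
\[
DH(U)[(1,P,|P|^2)]=w+w'\,(|P-a|^2-\tau)=:wL.
\]
Here $\bE L=1$, and $L>0$ because $w-\tau w'\ge w(0)$. Since $U$ is a Gaussian convolution, the chain rule gives $\nabla h=h\,\bE[LZ]$ and $D^2h=h(\bE[LZ\otimes Z]-I-\cD)$. Thus $\cC=\bE[LZ\otimes Z]-\bE[LZ]\otimes\bE[LZ]$ is a covariance matrix.

At $r=1$ we have $\partial_r\gamma_r=\Delta\gamma$, so $\partial_rh_r=DH(U)[\Delta U]=\Delta h+hd$. Moreover,
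\[
p\int h^{p-1}\Delta h=-p(p-1)\int h^p|\nabla\ell|^2=(p-1)\int h^p\Delta\ell.
\]
Hence $Q_w'=\int h^p[(p-1)(N-m+\Delta\ell)+pd]$, and we substitute $\Delta\ell=\tr\cC-N-d$.
\end{proof}

To bound $\tr\cC$ from below, fix a smooth non-decreasing $\kappa:[0,\infty)\to[0,1]$ that vanishes exactly at $0$ and equals $1$ on $[\Lambda^{-2},\infty)$. With $g(s)=\kappa(s)/s$, define
\[
\Pi:=\kappa(a^ta),\qquad G:=a\,g(a^ta)=g(aa^t)\,a.
\]
Then $G^ta=\Pi$, $0\le\Pi\le I$, and $\tr\Pi\ge m+\kappa(\sigma_{m+1}(a)^2)$. In particular,
\begin{equation}\label{trace}
\tr\cC\ge\la\Pi,\cC\rg\ge\tr\Pi+\la\Pi,D^2\ell\rg.
\end{equation}
With a constant $C_0$ depending on $\Lambda$ but not on $N$, we have
\begin{equation}\label{G}
\|G\|\le C_0,\qquad|Gz|\le C_0|az|,\qquad|\nabla G|\le C_0|\nabla a|.
\end{equation}
The last bound holds because a Lipschitz function acts on symmetric matrices with the same Lipschitz constant in the Hilbert-Schmidt norm.

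\begin{lemma}\label{lem:rank}
Let $\chi=\chi(\tau)$ be smooth with values in $[0,1]$, and let $J:=|\nabla a|+|\nabla w|$. Then
\[
\int h^p\chi\,(\tr\Pi-\tr\cC)\le C_0\bigl(\sqrt N+(p-1)N\bigr)\int h^p(\chi J+|\nabla\chi|)J+C\cE.
\]
Here $C_0$ depends only on $\Lambda$ and an upper bound for $w(\Lambda^2)$, while $C=C(N,\Lambda,w,\chi)$.
\end{lemma}
\begin{proof}
For vector fields $X,X'$, two integrations by parts give
\begin{equation}\label{ibp}
p\int h^pD^2\ell(X,X')=\int h^p\bigl[\partial_iX_j\,\partial_jX'_i-(\dv X+pX\cdot\nabla\ell)(\dv X'+pX'\cdot\nabla\ell)\bigr].
\end{equation}
We apply this to the rows of $F:=\chi wG$ and $A:=a/w$ and sum. Since $F^tA=\chi\Pi$, the left side becomes $p\int h^p\chi\la\Pi,D^2\ell\rg$.

Write $J_\chi:=\chi J+|\nabla\chi|$, so that $|\nabla(\chi w)|\le C_0J_\chi$. The first term on the right is
\[
\chi\,\partial_iG_{kj}\partial_ja_{ki}+w^{-1}\partial_i(\chi w)G_{kj}\partial_ja_{ki}+\chi w\,\partial_iG_{kj}\,a_{ki}\,\partial_j(w^{-1})+\la a\nabla(\chi w),G\nabla(w^{-1})\rg.
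\]
Its absolute value is at most $C_0\sqrt NJ_\chi J$, by~\eqref{G} and $|a|+|G|\le C_0\sqrt N$.

For the second term,~\eqref{pde} reads $\Div A+A\nabla\ell=\varphi/w$. We also have $|\Div A|\le C_0\sqrt NJ$, $|\Div F|\le C_0\sqrt NJ_\chi$, and $|F\nabla\ell|\le C_0\chi|A\nabla\ell|$. Therefore
\[
|\Div A+pA\nabla\ell|\le C_0(p-1)\sqrt NJ+2|\varphi|,\qquad|\Div F+pF\nabla\ell|\le C_0(\sqrt NJ_\chi+|\varphi|).
\]
By~\eqref{derivs}, the product of these is at most $C_0(p-1)NJ_\chi J+C|\varphi|\omega$. We conclude by~\eqref{trace} and Lemma~\ref{lem:error}.
\end{proof}

The following proposition reduces~\eqref{END} to an inequality at a single scale.

\begin{proposition}\label{prop:sum}
Suppose that $\sup_T\|P(T)\|\le b<m$. Let $Q$ be a positive linear combination of finitely many $Q_w$ such that $Q'\ge-C_1\cE(V)$ for every $V$ as above. Then~\eqref{END} holds for all rectifiable varifolds of finite mass. The constant depends only on $N,\Lambda,b,C_1$, the weights and coefficients of $Q$, and a lower bound for $\Psi$.
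\end{proposition}
\begin{proof}
We may assume that $\beta$ is finite. Multiplying $V$ by a cutoff at radius $R$ increases $\beta(\bR^N)$ by at most $CR^{-1}\mu(\bR^N)$, so we may also assume that $V$ has compact support.

\smallskip\noindent\textbf{Step 1.}
Let $V_r$ be the image of $V$ under $x\mapsto x/r$. Then $Q(V,rs)=r^mQ(V_r,s)$, so $r\,\partial_rQ(V,r)\ge-C_1r^m\cE(V_r)$. Moreover,
\[
c\int\bigl(r^{-m}\mu(B_r(y))\bigr)^{p-1}d\mu(y)\le Q(V,r)\le Cr^{-m(p-1)}\mu(\bR^N)^p.
\]
For the lower bound, write $\int(\gamma_r*\mu)^p=\int\gamma_r*(\gamma_r*\mu)^{p-1}d\mu$ and use $\gamma_r*\mu\ge cr^{-N}\mu(B_r(y))$ on $B_r(y)$. Integrating in $r$ and applying Fatou's lemma, we obtain
\begin{equation}\label{integrated}
\int_M\theta^p\,d\cH^m\le C\int_0^\infty r^m\cE(V_r)\,\frac{dr}r.
\end{equation}

\smallskip\noindent\textbf{Step 2.}
Fix $1<\alpha<m/b$. With $s=|z-y|/r$, define
\[
K(y,r):=\int(1+s)^{1-\alpha}d\beta(z),\qquad D(y,r):=\int s\,(1+s)^{-\alpha}d\beta(z).
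\]
Then $r\,\partial_rK=(\alpha-1)D$ and $K\le\beta(B_r(y))+2D$.

Let $r=1$. The field $X(z)=(z-y)(1+|z-y|^2)^{-\alpha/2}$ satisfies $\la P,DX\rg\ge(m-\alpha b)(1+|z-y|^2)^{-\alpha/2}$. Testing the first variation with it gives $\int(1+|z-y|)^{-\alpha}d\mu(z)\le CD(y,1)$. Consequently, for all $x$ and $y$,
\[
\tilde\rho(x)\le C(1+|x-y|)^\alpha D(y,1),\qquad\text{while}\qquad\tilde\beta(x)\ge e^{-(|x-y|+1)^2/4}\beta(B_1(y)).
\]
By Fubini's theorem,
\[
\cE(V)=\int\Bigl(\int\tilde\gamma(x-y)\,\tilde\rho^{\,p-1}\min\{\tilde\rho/\tilde\beta,1\}\,dx\Bigr)d\beta(y).
\]
We bound the minimum once by $1$ and once by $(\tilde\rho/\tilde\beta)^{2-p}$. As $0\le2-p<1$, both Gaussian integrals converge. The inner integral is therefore at most
\[
C\min\{D^{p-1},D\,\beta(B_1(y))^{p-2}\}\le CDK^{p-2}.
\]

\smallskip\noindent\textbf{Step 3.}
We apply Step~2 to $V_r$, whose first variation measure is $r^{1-m}$ times the image of $\beta$. Since $(m-1)p=m$, the powers of $r$ cancel and
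\[
r^m\cE(V_r)\le C\int r\,\partial_r\bigl(K(y,r)^{p-1}\bigr)\,d\beta(y).
\]
Because $0\le K\le\beta(\bR^N)$, the right side of~\eqref{integrated} is at most $C\beta(\bR^N)^p$.
\end{proof}

\section{Proof of the main theorem}

We begin with high dimensions, where $p-1$ is small and one weight suffices.

\begin{theorem}\label{thm:general}
For every $\Lambda\ge1$ there is a $C(\Lambda)$ such that, if $m\ge C(\Lambda)\sqrt N$, then every anisotropy satisfying~\eqref{Lambda} satisfies~\eqref{END} with $C=C(N,\Lambda,\min\Psi)$.
\end{theorem}
\begin{proof}
For $w=\sqrt{1+\tau}$ we have $d\ge c(\Lambda)J^2$. Lemmas~\ref{lem:derivative} and~\ref{lem:rank}, with $\chi\equiv1$, give
\[
Q_w'\ge\Bigl[c(\Lambda)-C_0\Bigl(\frac{\sqrt N}{m-1}+\frac N{(m-1)^2}\Bigr)\Bigr]\int h^pJ^2-C\cE.
\]
If $C(\Lambda)$ is large, the bracket is non-negative and $\Lambda<m$. Proposition~\ref{prop:sum} then applies.
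\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Let $F(\nu)=|\nu|\Psi_0(\nu^\perp)$ be the associated norm. Then $P(\nu^\perp)=I-\nu\otimes dF(\nu)/F(\nu)$ and $|dF(\nu)[z]|\le F(z)$, so $|P-I|\le\Lambda_0$.

Let $W$ be a $2$-plane. By the Kadec-Snobar theorem~\cite{KS}, there is a linear projection $R$ onto $W$ with $F(Rz)\le\sqrt2F(z)$. Hence $\tr(RP)=2-dF(\nu)[R\nu]/F(\nu)\ge2-\sqrt2$. For $a\in\cK_{\Psi_0}$, we deduce
\[
2-\sqrt2\le\tr(Ra)\le2\|R\|\,\|a|_W\|\le2\sqrt2\,\Lambda_0\|a|_W\|.
\]
Thus $\sigma_m(a)=\min_W\|a|_W\|>1/(5\Lambda_0)$. So~\eqref{Lambda} holds with $\Lambda=5\Lambda_0$ in a neighborhood of $\Psi_0$, and Theorem~\ref{thm:general} applies for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Taking $\ve_{N,m}$ small, we may assume that $\Psi\ge\frac12$ and $\|P(T)-T\|\le\ve$, where $\ve\le\frac1{2N}$ will be chosen last. The eigenvalues $s_1\ge\dots\ge s_N$ of $\bE T$ lie in $[0,1]$ and sum to $m$. Hence
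\[
s_m\ge\frac1N,\qquad\bE|T-\bE T|^2=\sum_is_i(1-s_i)\le2\sum_{i>m}s_i\le2Ns_{m+1}.
\]
The first bound holds for any average of planes and gives~\eqref{Lambda} with $\Lambda=2N$. The second gives $\tau\le2N\sigma_{m+1}(a)+C\ve$. With $\Gamma(t):=\kappa((t/4N)^2)>0$, it follows that
\begin{equation}\label{gain}
\tr\Pi\ge m+\Gamma(t)\quad\text{on }\{\tau\ge t\},\qquad\text{provided }\ve\le ct.
\end{equation}
We will choose thresholds $0<3t_0\le t_1<1$, first $t_1=t_1(N)$ and later $t_0$, and we assume $\ve\le ct_0$. The constants $c,C$ depend only on $N$, while $C'$ may also depend on $t_0$.

\smallskip\noindent\textbf{Step 1.}
We first prove a pointwise bound, in the spirit of Huisken's formula~\cite{Hui}. We have
\[
q\ge\bE|TY|^2=\bE\la TZ,Y\rg-\bE\la TZ,v\rg+S,\qquad\text{where }S:=\bE|Tv|^2.
\]
Replacing $T$ by $P$ in the first two terms costs at most $2\ve\omega$. By~\eqref{derivs}, these terms then become $m+\dv\varphi-\varphi\cdot v$. Therefore
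\begin{equation}\label{slack}
\cN:=q-m+2\ve\omega+|\dv\varphi|+|\varphi||v|\qquad\text{satisfies}\qquad\cN\ge\max\{S,q-m\}\ge0.
\end{equation}

\smallskip\noindent\textbf{Step 2.}
Let $\bar\tau=\tau+t_0$ and $w=1+\bar\tau^{1/4}$, so that $1\le w\le C$. For the rest of the proof, $d$ refers to this weight. It satisfies
\begin{equation}\label{diss}
d\ge c\bigl(\bar\tau^{-3/4}|\nabla a|^2+\bar\tau^{-7/4}|\nabla\tau|^2\bigr),\qquad\text{and hence}\qquad J^2\le C\bar\tau^{1/4}d.
\end{equation}
Lemmas~\ref{lem:derivative} and~\ref{lem:rank}, with $\chi\equiv1$, give $Q_w'\ge\int h^p[d-CJ^2+(p-1)(\tr\Pi-m)]-C'\cE$. We fix $t_1=t_1(N)$ so that $CJ^2\le d/2$ wherever $\bar\tau\le3t_1$. On $\{\tau\ge2t_1\}$ we have $J^2\le Cq$ by~\eqref{derivs}. Using~\eqref{gain}, we obtain
\begin{equation}\label{Qw}
Q_w'\ge\frac12\int\rho^pd+c\,\Gamma(t_0)\int_{\{\tau\ge t_0\}}\rho^p-C\int_{\{\tau\ge2t_1\}}\rho^pq-C'\cE.
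\end{equation}

\smallskip\noindent\textbf{Step 3.}
We claim that
\begin{equation}\label{nonflat}
\int_{\{\tau\ge2t_1\}}\rho^pq\le C\int_{\{\tau\ge t_1\}}\rho^p\cN.
\end{equation}
Let $\zeta(\tau)$ be a cutoff that vanishes for $\tau\le t_1$ and equals $1$ for $\tau\ge2t_1$. Inequality~\eqref{trace} for the weight $1$ gives
\[
q-\tr\Pi\ge\la\Pi,Dv\rg=G_{kj}\,\partial_j(av)_k-G_{kj}\,((\partial_ja)v)_k.
\]
Since $P=PT$, we have $|av|+|Gv|\le C\sqrt S$ and $|(\partial_ja)v|=|\bE[Y_jPv]|\le C\sqrt{qS}$. Also, $|\nabla(\zeta^2G)|\le C\zeta\sqrt q$. We multiply by $\rho^p\zeta^2$, integrate the first term by parts, and use~\eqref{gain} to find
\[
\int\rho^p\zeta^2\bigl(m+\Gamma(t_1)-q\bigr)\le C\int\rho^p\zeta\bigl(\sqrt{qS}+S\bigr).
\]
By~\eqref{slack}, $S\le\cN$ and $m+\Gamma(t_1)\ge(1+\Gamma(t_1)/m)(q-\cN)$. The bracket on the left is thus at least $cq-C\cN$, and Young's inequality gives~\eqref{nonflat}.

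\smallskip\noindent\textbf{Step 4.}
For the weight $1$ we have $Q_1'=(p-1)\int\rho^p(q-m)$. Let $\chi(\tau)$ be a cutoff that equals $1$ for $\tau\le2t_0$ and vanishes for $\tau\ge3t_0$, with $|\chi'|\le2/t_0$. Lemma~\ref{lem:rank} for the weight $1$, followed by~\eqref{diss}, gives
\[
\int\rho^p\chi\,(m-q)\le C\int_{\{\tau\le3t_0\}}\rho^p\Bigl(|\nabla a|^2+\frac{|\nabla a||\nabla\tau|}{t_0}\Bigr)+C'\cE\le Ct_0^{1/4}\int\rho^pd+C'\cE.
\]
By~\eqref{slack} and Lemma~\ref{lem:error},
\[
\int\rho^p(1-\chi)(q-m)\ge\int_{\{\tau\ge t_1\}}\rho^p\cN-2\ve\int_{\{\tau\ge2t_0\}}\rho^p\omega-C\cE.
\]
To bound the term with $\omega$, let $\xi(\tau)$ be a cutoff that vanishes for $\tau\le t_0$ and equals $1$ for $\tau\ge2t_0$. From $q=N+\dv v$ we get
\[
\int\rho^p\xi^2(q+p|v|^2)=\int\rho^p(N\xi^2-2\xi\,\nabla\xi\cdot v).
\]
Hence $\int\rho^p\xi^2\omega\le C\int\rho^p(\xi^2+|\nabla\xi|^2)$, and $|\nabla\xi|^2\le C'd$. Altogether,
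\begin{equation}\label{Q1}
Q_1'\ge c\int_{\{\tau\ge t_1\}}\rho^p\cN-(Ct_0^{1/4}+C'\ve)\int\rho^pd-C'\ve\int_{\{\tau\ge t_0\}}\rho^p-C'\cE.
\end{equation}

\smallskip\noindent\textbf{Step 5.}
Let $Q=Q_1+\eta Q_w$. By~\eqref{nonflat}, we can fix $\eta=\eta(N)>0$ so that the first term of~\eqref{Q1} absorbs $\eta$ times the third term of~\eqref{Qw}. We next fix $t_0$ with $Ct_0^{1/4}\le\eta/4$. Finally, we fix $\ve$ with $C'\ve\le\eta\min\{\frac14,c\,\Gamma(t_0)\}$. Then $Q'\ge-C'\cE$. Since $\|P\|\le\frac32<m$, Proposition~\ref{prop:sum} completes the proof.
\end{proof}

We next show that (AC1) does not suffice for~\eqref{END}.

\begin{proof}[Proof of Theorem~\ref{thm:spiral}]
Now $p>1$ is arbitrary. Choose an integer $n$ with $n^p>n+1$, and set $\lambda=\frac1{n+1}$ and $z=i\lambda\in\bC$. For $j=1,2$ and $k\ge0$, the segment $I^j_k=[z^k,z^{k+j}]$ has direction $i^ku_j$, where $u_1=(i\lambda-1)/\sqrt{1+\lambda^2}$ and $u_2=-1$. For $t\in\bR$, let
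\[
\zeta_2:=-(1+it),\qquad\zeta_1:=-\bigl(1+(in)^{-1}\bigr)\zeta_2.
\]
For the real inner product, $\zeta_2\cdot u_2=1$ and $\zeta_1\cdot(i\lambda-1)=t(\lambda-\frac1n)-1-\frac\lambda n$. We choose $t$ so that $\zeta_1\cdot u_1=1$.

In $\bR^N=\bR^{m-1}\times\bC\times\bR^{N-m-1}$, consider
\[
T_{jk}:=\bR^{m-1}\times\bR\,i^ku_j\times\{0\},\qquad P_{jk}:=I_{m-1}\oplus(i^k\zeta_j\otimes i^ku_j)\oplus0.
\]
These depend only on $j$ and the parity of $k$. The four planes are distinct, and $E=P_{jk}-T_{jk}$ satisfies $E=T_{jk}^\perp ET_{jk}$.

Let $\cK$ be the convex hull of $\bG(N,m)$ and the $P_{jk}$. Its elements are $(1-c)S+c(I_{m-1}\oplus A\oplus0)$, where $c\in[0,1]$, $0\le S\le I$, $\tr S=m$, and $\tr A=1$. If $c=0$, such a matrix has rank at least $m$. If $c>0$, choose $e\in\bC$ with $\la Ae,e\rg>0$. The quadratic form of the matrix is then positive definite on $\bR^{m-1}\times\bR e$, so the rank is again at least $m$. By Lemma~\ref{lem:bump}, there is a smooth $\Psi=1+\psi$ with $B_\Psi(T_{jk})=P_{jk}$ and with $\cK_\Psi$ in an arbitrarily small neighborhood of the compact convex set $\cK$. This $\Psi$ satisfies (AC1).

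Let $V:=\sum_{j,k}n^k\,v([0,1]^{m-1}\times I^j_k\times\{0\},1)$. Since $n\lambda<1$, its mass is finite, and so is the part of its first variation coming from the block $I_{m-1}$. For a smooth field $X$, let $X_k(x')$ be the $\bC$-component of $X(x',z^k,0)-X(x',0,0)$, so that $X_k=O(\lambda^k)$. The remaining part of $[\delta_\Psi V](X)$ is the absolutely convergent sum
\[
\int_{[0,1]^{m-1}}\sum_{j,k}(in)^k\zeta_j\cdot(X_{k+j}-X_k)\,dx'.
\]
For $k\ge2$, the coefficient of $X_k$ is $-(in)^k[(1-(in)^{-1})\zeta_1+(1-(in)^{-2})\zeta_2]=0$. Thus $\delta_\Psi V$ is a finite measure. On the other hand, $n^{kp}\,\cH^m(\{\theta\ge n^k\})\ge(n^p\lambda)^k\to\infty$.
\end{proof}

\section{Necessity of the rank condition}

\subsection{Lattice chains}

A \textbf{face} is a non-degenerate $m$-simplex with vertices in $\bZ^N$, and an \textbf{edge} is such an $(m-1)$-simplex. We write $\vec f$ and $\vec e$ for the parallel linear subspaces. A \textbf{chain} is a finite formal real combination of faces. A \textbf{load} is a finitely supported family $F=(F_e)$ of vectors $F_e\perp\vec e$. Its \textbf{resultant} is $\sum_eF_e$, and it is \textbf{balanced} if the resultant vanishes.

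For a face $f$ with outer unit conormals $n_e$, and $S\in\mathcal S_{\vec f}$, the load $(\cH^{m-1}(e)Sn_e)_{e\subset f}$ is balanced. This defines an injective map from $\mathcal S_{\vec f}$ to the space $U_f$ of balanced loads on the edges of $f$. It is an isomorphism, because $\dim U_f=(m+1)(N-m+1)-N=\dim\mathcal S_{\vec f}$.

Let $\partial f$ be the load corresponding to $S=B_\Psi(\vec f)$, and extend $\partial$ linearly. By the divergence theorem, the varifold $V_W$ of a chain $W\ge0$ satisfies
\begin{equation}\label{chain}
|\delta_\Psi V_W|(\bR^N)\le\sum_e|(\partial W)_e|.
\end{equation}

Let $b=\binom{2m+2}{m+1}$ and $n=m+N(m+1)b$. A \textbf{configuration} is a set of $n$ lattice points such that any $m+2$ of them are affinely independent and no two of its faces are parallel. We call $\Psi$ \textbf{generic} if, for every configuration, the loads $\partial f$ of its faces span all balanced loads on its edges.

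\begin{lemma}\label{lem:generic}
Generic anisotropies are residual in $C^1$, and $C^\infty$-dense among the uniformly polyconvex norms. If $\Psi$ is generic, then every balanced load is $\partial W$ for some chain $W$, and the matrices $B_\Psi(T)$ span $\bR^{N\times N}$.
\end{lemma}
\begin{proof}
\textbf{Step 1.}
Fix a configuration. We show that some choice of one vector from each $U_f$ spans the balanced loads. By Rado's theorem in its defect form~\cite{Rado,Perfect}, the largest rank of such a choice is $\min_{\mathcal R}(|\mathcal R|+\dim\sum_{f\notin\mathcal R}U_f)$, where $\mathcal R$ ranges over sets of faces. The balanced loads have codimension $N$ among all loads. It therefore suffices to show that the annihilator of $\sum_{f\notin\mathcal R}U_f$ has dimension at most $N+|\mathcal R|$.

An element of this annihilator is a family $X_e\in\bR^N/\vec e$ such that, for each $f\notin\mathcal R$, some $X_f\in\bR^N$ represents $X_e$ for all $e\subset f$. Suppose that no facet of an $(m+1)$-simplex lies in $\mathcal R$. Any two facets share an edge, so $X_{f'}-X_{f''}=(X_{f'}-X_f)+(X_f-X_{f''})\in\vec f$ for all facets $f,f',f''$. The spaces $\vec f$ intersect in $\{0\}$, so $X_{f'}=X_{f''}$.

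Call two faces linked if they lie in a set of $2m+2$ vertices spanning no face of $\mathcal R$. By the above, linked faces have the same $X_f$. Choose two faces independently and uniformly, and then a uniformly random set of $2m+2$ vertices containing both. By symmetry this set is uniformly distributed, so the faces are unlinked with probability at most $b|\mathcal R|/\binom n{m+1}$. Hence some face $f_0$ is linked to all but at most $b|\mathcal R|$ faces.

Each edge lies in $n-m$ faces. So at most $(m+1)b|\mathcal R|/(n-m)=|\mathcal R|/N$ edges lie in no face linked to $f_0$. The family $X$ is determined by its values on these edges and one further vector, which proves the dimension bound.

\smallskip\noindent\textbf{Step 2.}
By Step~1, a configuration has the spanning property whenever the $1$-jets of $\Psi$ at finitely many distinct planes avoid the zero set of a non-zero polynomial. This condition is open and dense in both spaces of the statement. There are countably many configurations, so Baire's theorem gives the first assertion.

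\smallskip\noindent\textbf{Step 3.}
Let $\Psi$ be generic and let $F$ be a balanced load on edges $e_1,\dots,e_r$. Since $\bZ^N$ is Zariski dense, there is a set $\mathcal P$ of $n-m$ lattice points that forms a configuration with the vertices of each $e_i$. Loads on the edges of $\mathcal P$ attain every resultant. Thus, modulo the image of $\partial$, each $F_{e_i}$ equals a load on the edges of $\mathcal P$. The sum of these loads is balanced, and hence lies in the image of $\partial$.

Finally, suppose that $\la B_\Psi(T),L\rg=0$ for all $T$, and let $x_e$ be the barycenter of $e$. By the divergence theorem, $\sum_eF_e\cdot Lx_e$ vanishes for $F=\partial f$, and hence for every balanced load. Taking opposite vectors on two translates of an edge shows that $L=0$.
\end{proof}

We call $\Psi$ \textbf{degenerate} if the convex cone generated by the matrices $B_\Psi(T)$ contains a matrix of rank less than $m$ in its interior. This condition is open in $C^1$ and incompatible with (AC1).

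\begin{proposition}\label{prop:tube}
If $\Psi$ is generic and degenerate, then~\eqref{MS} fails on compactly supported integral polyhedral varifolds.
\end{proposition}
\begin{proof}
Let $k=m-1$. The interior of the cone contains a rational matrix $A_0$ of rank at most $k$. Choose a basis $z_1^*,\dots,z_N^*$ of $\bZ^N$ with $A_0z_l^*=0$ for $l>k$, and let $z_l$ be the dual basis. Write $\mathsf t_z$ for translation by $z$, and $D_l:=\mathsf t_{z_l}-1$.

\smallskip\noindent\textbf{Step 1.}
A \textbf{cell} is the sum of the $m!$ faces $[x,x+u_{\sigma(1)},\dots,x+u_{\sigma(1)}+\dots+u_{\sigma(m)}]$ that triangulate a lattice parallelepiped with sides $u_1,\dots,u_m$. Every face belongs to a cell. A cell $\mathcal Q$ with direction $T$ and area $|\mathcal Q|$ has total stress $|\mathcal Q|B_\Psi(T)$.

The loads on its interior edges cancel, and opposite facets are triangulated by translates. Hence $\partial\mathcal Q=\sum_i(\mathsf t_{u_i}-1)G_i$, where $G_i$ has resultant $|\mathcal Q|B_\Psi(T)u_i^*$ and $u_i^*$ is the dual basis of $T$. We can write $\mathsf t_u-1=\sum_lD_lR_l$, where $R_l$ is a combination of translations whose coefficients sum to $u\cdot z_l^*$. It follows that $\partial\mathcal Q=\sum_lD_lF_l$, where $F_l$ has resultant $|\mathcal Q|B_\Psi(T)z_l^*$.

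Call a chain admissible if it is a positive combination of cells whose total stress is a positive multiple of $A_0$. For such a chain $S$, the loads $F_l$ with $l>k$ are balanced. By Lemma~\ref{lem:generic}, there are signed chains $S_l$ with
\begin{equation}\label{admissible}
\partial S=\sum_{l\le k}D_lF_l+\sum_{l>k}D_l\,\partial S_l.
\end{equation}
Rational planes are dense, so every interior point of the cone is the total stress of a positive combination of cells. We apply this to $A_0$ minus a small multiple of the stress of finitely many given cells, and rescale. This shows that every chain is dominated, coefficient by coefficient, by an admissible one.

We can therefore choose admissible chains $S^0,\dots,S^N$, with associated $F^i_l$ and $S^i_l$, such that $S^{i+1}\ge\sum_{l>k}|S^i_l|$.

\smallskip\noindent\textbf{Step 2.}
Write lattice points as $(z',z'')\in\bZ^k\times\bZ^{N-k}$ in the basis $z_l$. For large $R$ and $0\le i\le N$, let
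\[
\phi_i(z):=N^i\,(1-R^{-N}|z'|)_+\,(R+i-|z''|)_+^{N-i},
\]
where $s_+^0$ means $\mathbf 1_{\{s>0\}}$. Then $|D_l\phi_i|\le\phi_{i+1}$ for $l>k$ and $i<N$. Also $|D_l\phi_i|\le C$ for $l\le k$, and $\phi_N\le C$. Each $\phi_i$ is supported on at most $Cn_R$ points, where $n_R:=R^{Nk+N-k}$.

With $\phi*S:=\sum_z\phi(z)\mathsf t_zS$, define
\[
W:=\sum_{i\le N}\phi_i*S^i-\sum_{i<N}\sum_{l>k}(D_l\phi_i)*S^i_l.
\]
Our choices give $W\ge\phi_0*S^0$, and~\eqref{admissible} gives
\[
\partial W=\sum_{i<N}\sum_{l\le k}(D_l\phi_i)*F^i_l+\phi_N*\partial S^N.
\]
The chain $W$ has at most $Cn_R$ faces, each a translate of one of finitely many fixed faces. We round its coefficients up to integers. By~\eqref{chain}, the resulting integral varifold $V=v(M,\theta)$ satisfies
\[
\|V\|(\bR^N)\ge cR^Nn_R,\qquad\cH^m(M)\le Cn_R,\qquad|\delta_\Psi V|(\bR^N)\le Cn_R.
\]
Inequality~\eqref{MS} would give $R^{Nm}\le Cn_R=CR^{Nm-k}$, which is false for large $R$.
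\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:necessary}]
We show that every $\Psi$ violating (AC1) is a $C^1$ limit of degenerate anisotropies. The complement of (AC1) is then the closure of the open set of degenerate anisotropies, and both remaining assertions follow from Lemma~\ref{lem:generic} and Proposition~\ref{prop:tube}.

For $\ve>0$, let $K_\ve$ be the convex cone generated by all $B_\Psi(T)+E$ with $E=T^\perp ET$ and $|E|<\ve$. We claim that every $B_\Psi(T_0)$ is interior to $K_\ve$. Otherwise, there is an $L\ne0$ such that
\[
g(T):=\la B_\Psi(T),L\rg=\Psi(T)\la T,L\rg+\la B_\Psi(T),T^\perp LT\rg
\]
satisfies $g(T)\ge\ve|T^\perp LT|$ and $g(T_0)=0$. Then $T_0^\perp LT_0=0$ and $\la T_0,L\rg=0$. Each term of $g$ is a continuous function paired with a smooth one that vanishes at $T_0$. So $g$ is differentiable at its minimum $T_0$, and therefore $T^\perp LT=o(|T-T_0|)$.

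In block form with respect to $T_0\oplus T_0^\perp$, this says that $L_{22}H=HL_{11}$ for all $H:T_0\to T_0^\perp$. Both blocks are thus the same scalar, which vanishes since $\tr L_{11}=0$. Hence $L^2=0$, and $e^{tL}\xi$ is polynomial in $t$ for each simple $m$-vector $\xi$. By~\eqref{stress} and $g\ge0$, the function $\Psi(e^{tL}\xi)$ is non-decreasing. The polynomial is therefore bounded for $t\le0$, and so it is constant. Every $m$-plane is then invariant under $L$, so $L$ is scalar and $L=0$. This proves the claim.

A matrix in $\cK_\Psi$ of rank less than $m$ is consequently interior to $K_\ve$. It is then interior to the cone generated by finitely many of the $B_\Psi(T_j)+E_j$, and after a small perturbation the $T_j$ are distinct. Lemma~\ref{lem:bump} provides a degenerate $\Psi+\psi$ with $\|\psi\|_{C^1}\le C\ve$.
\end{proof}

\subsection{Polyconvex anisotropies}

\begin{proof}[Proof of Theorem~\ref{thm:polyconvex}]
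\textbf{Step 1.}
We prove (i) for surfaces in $\bR^4=\bR^{2\times2}$. For $y\in\mathbb S^1$, let $\xi_y=(e_1\otimes y)\wedge(e_2\otimes y)$, which spans $T_y=\bR^2\otimes y$. Write $\xi_y=y_1^2\alpha_1+y_1y_2\alpha_2+y_2^2\alpha_3$, and let $\mathcal X$ be the span of the $\alpha_i$. The exterior square of $\sum c_i\alpha_i$ is a non-zero multiple of $c_1c_3-c_2^2$. So the simple elements of $\mathcal X$ are the multiples of the $\xi_y$.

On the group $H$ of invertible linear maps of $\bR^4$ that fix $I_2$, consider
\[
\Phi_0(g):=\int\dist(g\xi_y,\mathcal X)\,dy,\qquad\Phi_1(g):=\int|g\xi_y|\,dy,
\]
where $dy$ is normalized. Suppose that $\Phi_0(g)=0$. Then $g$ maps each $T_y$ to a plane of the same family. After composing with a right multiplication, it preserves $T_{e_1}$, $T_{e_2}$, and $T_{(e_1+e_2)/\sqrt2}$, and so it is a left multiplication. Since $g(I_2)=I_2$, we conclude that $g(X)=AXA^{-1}$ with $|\det A|=1$. Then $|g\xi_y|=|A^{-t}y|^2$, so the set $\{\Phi_0=0,\ \Phi_1\le2\}$ is compact. Let $U$ be a relatively compact open neighborhood of this set in $H$.

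Let $\Psi_\ve^2:=\dist(\cdot,\mathcal X)^2+\ve^2|\cdot|^2$. For small $\ve$, compactness gives
\[
\int\Psi_\ve(g\xi_y)\,dy\ge\max\{\Phi_0(g),\ve\Phi_1(g)\}\ge2\ve>\ve=\int\Psi_\ve(\xi_y)\,dy\qquad\text{for }g\in\partial U.
\]
We replace $\Psi_\ve$ by a nearby generic uniformly polyconvex norm $\Psi$, and $dy$ by a nearby measure $\lambda$ of full support on the unit simple bivectors. The strict inequality persists, so $g\mapsto\int\Psi(g\xi)\,d\lambda$ has a local minimum $g_0\in U$.

By~\eqref{stress}, the matrix $A_0:=\int|g_0\xi|\,B_\Psi(\operatorname{span}g_0\xi)\,d\lambda(\xi)$ is orthogonal to every $L$ with $L(I_2)=0$. It therefore has rank at most $1$. Since $\lambda$ has full support and the $B_\Psi(T)$ span all matrices, no supporting hyperplane of their cone contains $A_0$. Thus $\Psi$ is degenerate, and Proposition~\ref{prop:tube} applies.

\smallskip\noindent\textbf{Step 2.}
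We prove (ii) for surfaces in $\bR^7=\bR\times\bC^3$, by symmetric criticality; cf.~\cite{Palais}. The group $\{\vartheta\in\bR^3:\vartheta_1+\vartheta_2+\vartheta_3=0\}$ acts by
\[
(x_0,w_1,w_2,w_3)\mapsto(x_0+\vartheta_1-\vartheta_2,\,e^{i\vartheta_1}w_1,\,e^{i\vartheta_2}w_2,\,e^{i\vartheta_3}w_3).
\]
With $(c_1,c_2,c_3)=(1,1,-2)$ and indices modulo $3$, define
\[
\Omega_j:=\frac1{ic_j}\,dx_0\wedge dw_j+d\bar w_{j+1}\wedge d\bar w_{j+2},\qquad\Psi(\xi)^2:=\sum_j|\Omega_j(\xi)|^2+\ve|\xi|^2.
\]
The action multiplies $\Omega_j$ by $e^{i\vartheta_j}$, so it preserves $\Psi$. Let $\phi_z(\vartheta_1,\vartheta_2)$ parametrize the orbit of $(0,z)$. Then $\phi_z^*\Omega_j=(z_j-\bar z_{j+1}\bar z_{j+2})e^{i\vartheta_j}\,d\vartheta_1\wedge d\vartheta_2$. The energy density $\Psi(\partial_1\phi_z\wedge\partial_2\phi_z)$ is independent of $\vartheta$, and its square is
\[
\sum_j|z_j-\bar z_{j+1}\bar z_{j+2}|^2+\ve\,|\partial_1\phi_z\wedge\partial_2\phi_z|^2.
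\]
The sum vanishes exactly at the origin and on the torus $\{|z_j|=1,\ z_1z_2z_3=1\}$. For small $\ve$, the density therefore has a local minimum $z$ near this torus.

By equivariance, the Euler-Lagrange expression of $\phi_z$ has the form $(E_0,(e^{i\vartheta_j}E_j)_j)$ with constant $E_j$. Moving the base point $(0,z)$ in a direction $\dot x$ is an equivariant variation. The derivative of the density along it is $E\cdot\dot x$ plus the divergence of an invariant, hence constant, vector field on the parameter plane. This derivative vanishes for all $\dot x$, so $E=0$.

The orbit is thus stationary. Since every $z_j\ne0$, the stabilizer is $2\pi\bZ(1,1,-2)$, and the orbit is a properly embedded cylinder. Its part in $\{|x_0|\le R\}$ has area $cR$ and first variation bounded independently of $R$.

\smallskip\noindent\textbf{Step 3.}
Let $\Psi_0$ be one of these norms on $\bigwedge_2\bR^{N_0}$, where $N_0\in\{4,7\}$. Write $\bR^N=\bR^{N_0}\times\bR^{m-2}\times\bR^{N'}$, and let $\eta$ be a unit $(m-2)$-vector of the middle factor. Decompose $m$-vectors orthogonally as $\xi=\xi'\wedge\eta+\xi''$ with $\xi'\in\bigwedge_2\bR^{N_0}$, and let $\Psi(\xi)^2=\Psi_0(\xi')^2+|\xi''|^2$.

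In case (i), this function need not be smooth at $\xi'=0$. We replace it by its regularized maximum with $c|\xi'|^2+2|\xi''|^2$, for small $c$, using a smooth, convex, monotone, one-homogeneous regularization. The result is uniformly polyconvex and is unchanged near $\xi''=0$.

In both cases,~\eqref{stress} gives $B_\Psi(T\times\bR^{m-2})=B_{\Psi_0}(T)\oplus\Psi_0(T)I_{m-2}\oplus0$. Let $V=v(M,\theta)$ be a non-zero compactly supported $2$-varifold in $\bR^{N_0}$, and let $R$ be the ratio of its mass to its total first variation. Inequality~\eqref{MS} for $V\times[0,R]^{m-2}$ gives $R^m\le C\cH^2(M)R^{m-2}$, which is~\eqref{MS} for $V$. So (i) follows from Step~1.

For (ii), the product of the cylinder with $\bR^{m-2}$ is stationary. Its part over a ball of radius $R$ in $\bR\times\bR^{m-2}$ has area $cR^{m-1}$ and first variation at most $CR^{m-2}$. Since $(m-1)^2>m(m-2)$, this completes the proof.
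\end{proof}

\begin{remark}\label{rmk:final}
We close with one consequence and two limitations.
\begin{enumerate}[(i)]
\item The minimization in Step~1, applied to the unperturbed inner product norm $\Psi_\ve$, gives an average stress of rank one on $\bG(4,2)$. The extension in Step~3 gives one of rank $m-1$. So (AC1) fails for an inner product norm whenever $N\ge m+2$, including the case left open in~\cite{JKL}.
\item The anisotropies of Theorem~\ref{thm:spiral} are not convex; being open in $C^1$, (AC1) is weaker than convexity in codimension one. We do not know whether~\eqref{END} holds for every convex even hypersurface anisotropy in every dimension, or under the full atomic condition.
\item Theorem~\ref{thm:necessary} does not exclude exceptional anisotropies that satisfy~\eqref{MS} without (AC1). It also concerns~\eqref{MS} itself, and not the weaker inequality in Theorem~\ref{thm:polyconvex}(ii).
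\end{enumerate}
\end{remark}

\end{document}
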